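\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tO}{\tilde O}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\poly}{poly}

\title{Parallel Maximum Flow in Matrix Multiplication Work\\ and Subpolynomial Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized parallel algorithm that computes an exact maximum flow in a directed $n$-vertex graph with polynomially bounded integer capacities in $n^{\omega+o(1)}$ work and $n^{o(1)}$ depth. Here $\omega\le 9/4$ is the matrix multiplication exponent. Previous algorithms either have depth about $\sqrt n$ or more \cite{LS14,BGJV25}, or reach small depth with a large polynomial amount of work, $\tO(m^{\omega+4})$ for minimum cost flow \cite{OS93}. Our work bound is that of transitive closure. On dense graphs it is $m^{9/8+o(1)}$, and it is almost linear if $\omega=2$. As a consequence, minimum cost flow takes $n^{2\omega+o(1)}$ work and $n^{o(1)}$ depth.

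The main building block is an algebraic form of capacity scaling. It finds an exact minimum cut with vertex capacities using a polylogarithmic number of matrix operations, on matrices whose dimension grows only logarithmically with the capacities.
\end{abstract}

\section{Introduction}

Parallel algorithms for exact flows fall into two families. Interior point methods use little work, and van den Brand, Gholizadeh, Jiang and de Vos \cite{BGJV25} brought it down to $\tO(m+n^{1.5})$. Their depth is tied to an iteration count of $\tO(\sqrt n)$. Algebraic methods have polylogarithmic depth, and they find the size of a maximum bipartite matching with $n^{\omega+o(1)}$ work. But they treat every unit of capacity as a separate vertex. Even after scaling, this makes them very expensive on capacitated networks \cite{KUW86,MVV87,OS93}. It is natural to ask whether capacities really carry this cost.

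\begin{center}
\fbox{\parbox{0.9\textwidth}{\centering\textbf{Question:} \emph{Can exact max flow be solved in subpolynomial depth with the work of matrix multiplication?}}}
\end{center}

We show that it can, for graphs of every density.

\begin{theorem}[Informal]
Exact max flow can be computed by a randomized algorithm in $n^{\omega+o(1)}$ work and $n^{o(1)}$ depth.
\end{theorem}

\paragraph{Techniques.}
We encode a vertex of capacity $2^w$ by a subspace that is a tensor product of $w$ planes and some random lines. The resulting matrix is huge, and its rank is the optimal value. We compute the rank one tensor factor at a time, without writing the matrix down. This handles $\tO(n)$ capacities. A graph can have $n^2$ edge capacities, so we replace them by $\tO(n)$ random vertex capacities that preserve cuts approximately. Finally, we turn approximate cuts into exact flows by a recursion that uses the DAG projections of Haeupler, Jiang and Saranurak \cite{HJS26}.

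\subsection{Our Results}

\paragraph{Max Flow.}
The input is a directed graph $G=(V,E)$ with $n$ vertices, $m\le n^2$ edges, integer capacities $u$ and terminals $s,t$.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given a directed graph with integer capacities at most $U$ (where $U\ge2$), computes with high probability a maximum $s$-$t$ flow and a minimum $s$-$t$ cut in $n^{\omega+o(1)}\log U$ work and $n^{o(1)}\log U$ depth.
\end{theorem}

With $\omega\le 9/4$ \cite{Ope26}, the work for polynomial capacities is $n^{2.25+o(1)}$. For $m\ge n^{1.76}$ this improves on Lee and Sidford \cite{LS14} in both work and depth. Compared with \cite{BGJV25} on dense graphs, it spends a factor $n^{1/4+o(1)}$ in work to remove the $\sqrt n$ from the depth. The usual reductions give the same bounds for vertex capacities, bipartite $b$-matching and maximum weight closure.

\paragraph{Cuts in Polylogarithmic Depth.}
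If only a cut is wanted, we obtain polylogarithmic depth and do not need \cite{HJS26}.

\begin{theorem}\label{thm:cuts}
In a directed graph with polynomially bounded integer capacities, each of the following can be computed with high probability in $n^{\omega+o(1)}$ work and $\polylog(n)$ depth:
\begin{enumerate}
\item an exact minimum $s$-$t$ vertex cut, if the capacities are on the vertices (infinite capacities are allowed, provided some finite cut exists);
\item an $O(\log^3 n)$-approximate minimum $s$-$t$ cut, if the capacities are on the edges.
\end{enumerate}
\end{theorem}

\paragraph{Min-Cost Flow.}
A standard reduction from costs to cuts gives the following.

\begin{corollary}\label{cor:cost}
For polynomially bounded integer costs and capacities, a minimum cost maximum flow can be computed with high probability in $n^{2\omega+o(1)}$ work and $n^{o(1)}$ depth.
\end{corollary}

\subsection{Related Work}

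\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
\textbf{Problem}&\textbf{Work}&\textbf{Depth}&\\ \hline
min-cost flow&$m^{1+o(1)}$&$m^{1+o(1)}$&\cite{CKL22}\\ \hline
min-cost flow&$\tO(m\sqrt n)$&$\tO(\sqrt n)$&\cite{LS14}\\ \hline
min-cost flow&$\tO(m+n^{1.5})$&$\tO(\sqrt n)$&\cite{BGJV25}\\ \hline
min-cost flow&$\tO(m^{\omega+4})$&$\tO(1)$&\cite{OS93}\\ \hline
max flow&$n^{\omega+o(1)}$&$n^{o(1)}$&\textbf{This paper}\\ \hline
min-cost flow&$n^{2\omega+o(1)}$&$n^{o(1)}$&\textbf{This paper}\\ \hline
\end{tabular}
\caption{Exact parallel flow algorithms for polynomially bounded data. The work of \cite{OS93} is quoted from \cite{BGJV25}.}
\end{table}

\paragraph{Algebraic Algorithms.}
Expressing matching size as a rank is due to Edmonds \cite{Edm67} and Lov\'asz \cite{Lov79}. Cheriyan \cite{Che97} computes unweighted vertex covers and related structures with matrix multiplication work. For degree bounds of total size $\phi$, Gabow and Sankowski \cite{GS13} solve $b$-matching algebraically with matrices of dimension $\phi$. Our matrices have dimension $O(n\log U)$, while $\phi$ can be $nU$.

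\paragraph{Parallel Flow.}
Approximate max flow in undirected graphs takes near-linear work and polylogarithmic depth \cite{AKL24}. Haeupler, Jiang and Saranurak \cite{HJS26} reduce exact directed max flow to $n^{o(1)}$-approximate max flow on DAGs, and leave the parallel complexity of both open. The strongly polynomial algorithm of Karczmarz and Pilarski \cite{KaP26} has $\tO(mn)$ work and $\tO(m)$ depth. With exponential capacities max flow is P-complete \cite{GSS82}, so some dependence of the depth on $\log U$ is to be expected.

\paragraph{Reachability.}
For this special case, Ashvinkumar, Bernstein, Probst Gutenberg and Saranurak \cite{ABPS26} obtain depth $n^{0.136}$ with $\tO(n^2)$ work. Kogan and Parter \cite{KoP26} obtain polylogarithmic depth with $\tO(T^{\omega/2})$ work, where $T$ is the size of the transitive closure. For $T=\Theta(n^2)$, Theorem~\ref{thm:main} solves max flow with the same work, up to a factor $n^{o(1)}$.

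\subsection{Open Questions}
Unless $\omega=2$, our work is not almost linear, and we do not obtain near-linear work with depth $n^{1/2-\Omega(1)}$. Two further gaps remain. The depth in Theorem~\ref{thm:main} is subpolynomial rather than polylogarithmic, and for min-cost flow we pay the exponent $2\omega$ rather than $\omega$.

\subsection*{Outline}
Section~\ref{sec:prelim} collects the tools we cite, and Section~\ref{sec:overview} explains the ideas. Sections~\ref{sec:vertex} and~\ref{sec:edge} prove the two parts of Theorem~\ref{thm:cuts}. Section~\ref{sec:dag} computes flows on DAGs. Section~\ref{sec:full} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:cost}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Parallel Computing.}
We measure work and depth on a PRAM whose words have $\Omega(\log(nU))$ bits. The notation $\tO(\cdot)$ hides polylogarithmic factors. \emph{With high probability} (w.h.p.) means with probability at least $1-n^{-c}$, for any desired constant $c$. Logarithms are binary, and $x^+=\max(x,0)$, $x^-=\max(-x,0)$.

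\subsection{Linear Algebra}
Let $\omega$ be the exponent of matrix multiplication in characteristic zero. A bilinear algorithm over $\mathbb Q$ works modulo every large prime and has logarithmic depth. So $N\times N$ matrices over a large prime field $\F_p$, or with $O(\log N)$-bit integer entries, are multiplied in $N^{\omega+o(1)}$ work and $\polylog(N)$ depth. Repeated squaring gives transitive closures within the same bounds. Kaltofen and Pan \cite{KP91} compute determinants and inverses within these bounds w.h.p., when $p$ is a large enough polynomial in $N$.

\begin{lemma}\label{lem:normal}
Let $p$ be a prime that is a large enough polynomial in $N$, and let $A$ be a matrix over $\F_p$ with $O(N)$ rows and columns. In $N^{\omega+o(1)}$ work and $\polylog(N)$ depth we can find w.h.p.\ invertible $P,Q$ with $PAQ=\left(\begin{smallmatrix}I_r&0\\0&0\end{smallmatrix}\right)$.
\end{lemma}
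\begin{proof}
Multiply $A$ on both sides by uniformly random square matrices. By the Schwartz--Zippel lemma, w.h.p.\ these are invertible and the leading principal minors of the product are nonzero exactly up to order $r=\operatorname{rank}A$. Find $r$ by binary search, invert the leading $r\times r$ block, and use it to clear the other blocks.
\end{proof}

\subsection{Graphs}
We merge parallel edges. For $X\subseteq V$, let $\delta^+X$ be the set of edges leaving $X$. Sums of a vector over a set are written $u(\delta^+X)$, $b(X)$, and so on. For $f\in\mathbb R^E$, let $\partial f(v)$ be the outflow minus the inflow at $v$. For a supply vector $b\in\Z^V$ with $b(V)=0$, define the \emph{deficiency}
\[
\Delta(b,u)=\max_{X\subseteq V}\ \bigl(b(X)-u(\delta^+X)\bigr).
\]
Attach a source with capacities $b^+$ and a sink with capacities $b^-$. The cut defined by $X$ then has capacity $b^+(V)-b(X)+u(\delta^+X)$. Hence one max flow computation gives an integral $g$ with
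\begin{equation}\label{eq:gale}
0\le g\le u,\qquad \|b-\partial g\|_1=2\Delta(b,u).
\end{equation}

\begin{lemma}[Flow rounding \cite{Coh95}]\label{lem:round}
Consider a circulation whose values are multiples of $2^{-k}$, and arbitrary edge costs. In $\tO(km)$ work and $\tO(k)$ depth we can round each value up or down to an integer, so that the result is a circulation of no larger cost.
\end{lemma}
\begin{proof}
The edges carrying an odd multiple of $2^{-k}$ have even total degree at each vertex. Split them into closed trails, and push $2^{-k}$ around each trail in a direction that does not increase the cost. Repeat with $k-1$.
\end{proof}

An \emph{$\alpha$-approximate pair} is a feasible $s$-$t$ flow together with an $s$-$t$ cut whose capacity is at most $\alpha$ times the value of the flow.

\begin{theorem}[{\cite[Theorems 1.2 and 1.3, Lemma 4.18]{HJS26}}]\label{thm:hjs}
Suppose an oracle returns $n^{o(1)}$-approximate pairs on DAGs with a given topological order and polynomially bounded integer capacities. Then a randomized algorithm computes w.h.p.\ an exact max flow in any directed graph with polynomially bounded integer capacities. Outside the oracle it uses $(m+n)^{1+o(1)}$ work and $n^{o(1)}$ depth. It calls the oracle in $n^{o(1)}$ rounds, on DAGs with $n^{1+o(1)}$ vertices in total.
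\end{theorem}

In \cite{HJS26} the size of the oracle instances is expressed in edges. The count in vertices reflects the width $n^{o(1)}$ of their projections. It is the form of the reduction that they use to transfer an $\tO(n^2)$-time algorithm from DAGs to general graphs \cite[Section 1.3]{HJS26}.

\section{Overview}\label{sec:overview}

\paragraph{Capacities as tensor factors.}
Consider bipartite $b$-matching in which every vertex has capacity $1$ or $2$. The usual approach doubles the vertices of capacity $2$ and gives all copies independent variables. We use much less randomness. Each edge $ij$ gets one variable $M_{ij}$. A vertex of capacity $2$ gets the two unit vectors of $\F^2$, and a vertex of capacity $1$ gets one random vector. The entry for two vectors is $M_{ij}$ times their inner product. The rank is still the optimum, because an optimal solution can be split evenly into two matchings.

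The part of this matrix that belongs to capacity $2$ has the form $M'\otimes I_2$. So we can run Gaussian elimination on $M'$ \emph{before} doubling. Afterwards few rows and columns of capacity $2$ remain, and we can afford to double those. With one tensor factor per bit, the same step removes the highest bit of arbitrary capacities while the dimension stays bounded.

\paragraph{Too many edges.}
Subdividing the edges would create $m$ vertices. Instead, we multiply each capacity by a random heavy-tailed factor and charge each vertex only for its \emph{largest} edge in the cut. This charge can be expressed with $O(\log n)$ auxiliary vertices per vertex. Up to polylogarithmic factors, it dominates the true capacity of all cuts at once, and it is no larger in expectation on a fixed cut.

\paragraph{From cuts to flows.}
The steps so far produce no flow. On a DAG, split the topological order into $K$ blocks. A path changes block fewer than $K$ times, so the flow between blocks has small $\ell_1$ norm. Multiplicative weights can therefore find it with $\tO(K^2)$ cut computations. The blocks are then solved \emph{simultaneously} by exact recursive calls. The factor $K^2$ is thus added at each level of the recursion rather than multiplied, which keeps the depth subpolynomial.

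\section{Minimum Cuts with Vertex Capacities}\label{sec:vertex}

Let $H=(L\cup R,E)$ be bipartite with weights $a\in\Z_{\ge0}^{L\cup R}$. An \emph{$a$-matching} is a multiset of edges in which each vertex $i$ has degree at most $a_i$. Its maximum size $\nu(a)$ equals the minimum weight of a vertex cover, by max-flow min-cut. The goal of this section is the following lemma.

\begin{lemma}\label{lem:cover}
In a bipartite graph with $n$ vertices and polynomially bounded integer weights, a minimum weight vertex cover can be found w.h.p.\ in $n^{\omega+o(1)}$ work and $\polylog(n)$ depth.
\end{lemma}

\subsection{Folded Matrices}
Let $e_0,e_1$ be the unit vectors of $\F^2$, and let $\langle\cdot,\cdot\rangle$ be the standard bilinear form.

\begin{definition}
A \emph{folded matrix of height $J$} is a matrix $M$ in which each row or column $i$ has a \emph{level} $w_i\in\{0,\dots,J\}$ and vectors $\alpha_i^{\ell}\in\F^2$ for $w_i<\ell\le J$. For $\sigma\in\{0,1\}^{w_i}$ put
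\[
\alpha_{i,\sigma}=e_{\sigma_1}\otimes\dots\otimes e_{\sigma_{w_i}}\otimes\alpha_i^{w_i+1}\otimes\dots\otimes\alpha_i^{J}\in\F^{2^J}.
\]
The \emph{unfolding} $\widehat M$ has $2^{w_i}$ rows $(i,\sigma)$ for each row $i$, and $2^{w_j}$ columns $(j,\tau)$ for each column $j$. Its entries are
\[
\widehat M_{(i,\sigma),(j,\tau)}=M_{ij}\,\langle\alpha_{i,\sigma},\alpha_{j,\tau}\rangle .
\]
\end{definition}

Suppose every weight in $H$ has the form $a_i=2^{w_i}$ with $w_i\le J$. The \emph{generic} folded matrix of $H$ has rows $L$, columns $R$ and levels $w_i$. Its entry $M_{ij}$ is an indeterminate for $ij\in E$ and is zero otherwise. All coordinates of the vectors $\alpha_i^\ell$ are further, distinct indeterminates.

\begin{lemma}\label{lem:rank}
Over any field, the unfolding of the generic folded matrix has rank $\nu(a)$.
\end{lemma}
\begin{proof}
A vertex cover of weight $\nu(a)$ gives $\nu(a)$ rows and columns that contain all nonzero entries of $\widehat M$. So the rank is at most $\nu(a)$.

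For the lower bound we use induction on $J$. If $J=0$, set the variables of a maximum matching to $1$ and the others to $0$.

Let $J\ge1$, and view a maximum $a$-matching as a bipartite multigraph. We split it by an Euler partition \cite{Gab76}. At each vertex, group the incident edges into pairs, leaving at most one unpaired. The pairs link the edges into paths and cycles. The cycles are even, because pairs at $L$ and pairs at $R$ alternate along them. Color the edges of each path and cycle alternately with $0$ and $1$. A vertex of level $w\ge1$ now has at most $2^{w-1}$ edges of each color. A vertex $i$ of level $0$ has at most one edge. Give $i$ the color $c$ of that edge, or color $0$ if there is none, and substitute $\alpha_i^1=e_c$.

After the substitution, the first tensor factor of every vector is $e_0$ or $e_1$. Hence $\widehat M$ is block diagonal, with one block for each color $c$. Block $c$ is the unfolding of a generic folded matrix of height $J-1$. In it, each vertex of level $w\ge1$ has level $w-1$, the level-$0$ vertices of color $c$ keep level $0$, and the other level-$0$ vertices are absent. The edges of color $c$ form a feasible solution of this smaller instance. By induction, the rank of block $c$ is at least their number. So the two ranks add up to at least $\nu(a)$, and a substitution cannot increase the rank.
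\end{proof}

\subsection{Computing the Rank}
To recover a cover we need slightly more than one rank. Let some columns of level $0$ be marked as \emph{probes}. Each probe unfolds to a single column.

\begin{lemma}\label{lem:elim}
Let $M$ be a folded matrix over $\F_p$ of height $J=O(\log N)$ with at most $N$ rows and $N$ columns, where $p$ is as in Lemma~\ref{lem:normal}. In $N^{\omega+o(1)}$ work and $\polylog(N)$ depth we can compute w.h.p.\ the rank of the non-probe columns of $\widehat M$, and decide for every probe whether it lies in their span.
\end{lemma}
\begin{proof}
Call a row or column \emph{full} if its level equals the current height $J$. For a full row $i$, the vectors $\alpha_{i,\sigma}$ are the standard basis of $\F^{2^J}$. This has two consequences.

First, applying an invertible matrix $P$ to the full rows of $M$ applies $P\otimes I$ to the corresponding rows of $\widehat M$. Second, adding a multiple of a full row $i$ to any other row $k$ of $M$ amounts to row operations on $\widehat M$, because
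\[
\sum_{\sigma}\langle\alpha_{k,\rho},\alpha_{i,\sigma}\rangle\,\widehat M_{(i,\sigma),(j,\tau)}
=M_{ij}\,\langle\alpha_{k,\rho},\alpha_{j,\tau}\rangle
\]
for every copy $\rho$ of $k$ and every column $(j,\tau)$. The same holds for columns. While $J\ge1$, no probe is full. So these operations never add a probe to another column, and they preserve the answers we seek.

While $J\ge1$, perform the following steps.
\begin{enumerate}
\item \emph{Eliminate.} By Lemma~\ref{lem:normal}, bring the submatrix of full rows and full columns to the form $\left(\begin{smallmatrix}I_r&0\\0&0\end{smallmatrix}\right)$. Use the $r$ pivots to clear all other entries in their rows and columns. The pivots now unfold to an isolated identity matrix of order $r2^J$. Delete them, and add $r2^J$ to a counter.
\item \emph{Compress.} The remaining full rows are zero in all full columns. There are at most $N$ non-full columns, so these rows have rank at most $N$. By Lemma~\ref{lem:normal}, transform them so that at most $N$ are nonzero, and delete the others. Treat the full columns in the same way.
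\item \emph{Lower the height.} Replace each full row or column by two copies of level $J-1$, one with $\alpha^J=e_0$ and one with $\alpha^J=e_1$. Now every row and column has a vector $\alpha^J$. Multiply each entry $M_{ij}$ by $\langle\alpha_i^J,\alpha_j^J\rangle$, discard the vectors $\alpha^J$, and decrease $J$ by one. The unfolding does not change, since inner products of tensor products factor.
\end{enumerate}
Step 3 creates only rows and columns that are full at the new height. So all non-full rows and columns are original ones, and there are at most $N$ of each, as used in Step 2. After Step 3 the matrix has at most $3N$ rows and $3N$ columns. Each iteration therefore takes $O(1)$ matrix products and calls to Lemma~\ref{lem:normal}.

At height $0$ we have $\widehat M=M$. Apply Lemma~\ref{lem:normal} to the non-probe columns to obtain $P$ and $r$. The rank is $r$ plus the counter. A probe $z$ lies in the span exactly when $Pz$ vanishes outside its first $r$ coordinates.
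\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Replace each vertex $i$ by one twin of weight $2^w$ for each nonzero bit $w$ of $a_i$. Twins inherit all adjacencies, so $\nu$ does not change. For each $j\in R$, also add a twin of weight $1$ as a probe. This gives $N=O(n\log n)$ vertices and height $J=O(\log n)$.

Substitute random elements of $\F_p$ into the generic folded matrix. Its minors have polynomially bounded degree, so for a large enough $p=\poly(n)$ the rank is preserved w.h.p., both without probes and with any single probe. By Lemmas~\ref{lem:rank} and~\ref{lem:elim}, we obtain the set
\[
Z=\{j\in R:\ \text{increasing $a_j$ by one increases $\nu$}\}.
\]
Since the weights are integers, $Z$ consists of the vertices of $R$ that lie in every minimum cover.

Suppose $Y_1\cup Z_1$ and $Y_2\cup Z_2$ are minimum covers, with $Y_i\subseteq L$ and $Z_i\subseteq R$. Then $(Y_1\cup Y_2)\cup(Z_1\cap Z_2)$ and $(Y_1\cap Y_2)\cup(Z_1\cup Z_2)$ are covers of the same total weight, so both are minimum. Hence some minimum cover meets $R$ exactly in $Z$. That cover contains the set $Y$ of vertices of $L$ with a neighbor outside $Z$. As $Y\cup Z$ is itself a cover, it is minimum, and we return it.
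\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cuts}, part 1]
Replace infinite capacities by a number larger than the sum of the finite ones. Delete the edges entering $s$ or leaving $t$, and let $V'=V\setminus\{s,t\}$. Build a bipartite graph with a left copy $v'$ and a right copy $v''$ of each $v\in V'$, both of weight $a_v$, the capacity of $v$. Add $s'$ and $t''$, each of weight $2a(V')+1$. The edges are $v'w''$ for $(v,w)\in E$, and $v'v''$ for $v\in V'$.

A minimum cover avoids $s'$ and $t''$ and contains a copy of each $v\in V'$. Its weight is $a(V')+a(S)$, where $S$ is the set of vertices with both copies in the cover. The set $S$ separates $s$ from $t$. Indeed, on a path $s,v_1,v_2,\dots,t$ avoiding $S$, the cover would contain $v_1''$, hence not $v_1'$, hence $v_2''$, and eventually $t''$.

Conversely, let $S$ be a separator. Take both copies of the vertices in $S$, the right copy of each vertex reachable from $s$ in $G-S$, and the left copy of every other vertex of $V'$. This is a cover of weight $a(V')+a(S)$. So Lemma~\ref{lem:cover} yields a minimum separator.
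\end{proof}

\section{Approximate Cuts with Edge Capacities}\label{sec:edge}

We need a cut routine that is exact in the supplies and loses only in the capacities. Its analysis uses a union bound in the style of cut sparsification \cite{BK96}. Estimating a sum by a maximum of randomly scaled terms is an idea familiar from \cite{Coh97}.

\begin{lemma}\label{lem:oracle}
Let $u$ and $b$ be polynomially bounded and integral, with $b(V)=0$. For an integer $\kappa=O(\log^3n)$, we can find w.h.p.\ a set $X\subseteq V$ with
\[
b(X)-u(\delta^+X)\ \ge\ \Delta(b,\kappa u)
\]
in $n^{\omega+o(1)}$ work and $\polylog(n)$ depth.
\end{lemma}
\begin{proof}
Delete edges of capacity zero and let $q=\lceil 2\log n\rceil+1$. For each edge, independently draw $g_e\in\{0,\dots,q\}$ with $\Pr[g_e\ge k]=2^{-k}$ for $0\le k\le q$. Set $\hat u_e=2^{\lceil\log u_e\rceil+g_e}$. These values lie in $\{2^0,\dots,2^{\Lambda-1}\}$ for some $\Lambda=O(\log n)$, and
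\begin{equation}\label{eq:mean}
\mathbb E[\hat u_e]\le(q+2)\,u_e .
\end{equation}

\paragraph{All cuts are dominated.}
Let $\theta$ be a power of two. If $u_e>\theta/n^2$, then $\Pr[\hat u_e>\theta]\ge\min(1,u_e/(2\theta))$, and so $\Pr[\hat u_e\le\theta]\le\exp(-u_e/(2\theta))$. The other edges have total capacity at most $\theta$. For disjoint $A,B\subseteq V$, let $u(A,B)$ be the capacity from $A$ to $B$. It follows that
\[
\Pr[\text{every edge from $A$ to $B$ has }\hat u_e\le\theta]\ \le\ \exp\Bigl(-\frac{u(A,B)-\theta}{2\theta}\Bigr).
\]
There are at most $(2n)^k$ pairs with $|A|+|B|=k$, and $\Lambda$ values of $\theta$. Take an integer $\gamma=O(\log n)$ with a large enough constant. By a union bound, with probability at least $9/10$ the following holds for all $A,B,\theta$:
\begin{equation}\label{eq:dense}
\text{if every edge from $A$ to $B$ has $\hat u_e\le\theta$, then }u(A,B)\le\gamma\theta(|A|+|B|).
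\end{equation}

Assume this. For $X\subseteq V$, let $\lambda_X(v)$ be the largest $\hat u_e$ over the edges of $\delta^+X$ incident to $v$, or $0$ if there is none. Let $A_i$ and $B_i$ be the vertices with $\lambda_X(v)=2^i$ inside and outside $X$, respectively. Every edge from $A_i$ to $B_j$ has $\hat u_e\le2^{\min(i,j)}$. So \eqref{eq:dense} gives $u(A_i,B_j)\le\gamma(2^i|A_i|+2^j|B_j|)$. Summing over $i$ and $j$, with $\beta=\gamma\Lambda$,
\begin{equation}\label{eq:dom}
u(\delta^+X)\le\beta\sum_{v\in V}\lambda_X(v)\qquad\text{for all }X\subseteq V.
\end{equation}

\paragraph{The auxiliary network.}
We build a vertex-capacitated network with new terminals $s^*,t^*$. The vertices of $V$ have infinite capacity.
\begin{itemize}
\item If $b_v>0$, join $s^*$ to $v$ through a \emph{supply vertex} of capacity $b_v$. If $b_v<0$, join $v$ to $t^*$ through a \emph{demand vertex} of capacity $-b_v$.
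\item For each $v$ and $0\le i<\Lambda$, add two \emph{ports} $v_i^{\rm out}$ and $v_i^{\rm in}$ of capacity $\beta2^i$.
\item For each edge $(v,w)$ with $\hat u_{(v,w)}=2^i$, include both paths $v\to v_i^{\rm out}\to w$ and $v\to w_i^{\rm in}\to w$.
\end{itemize}
This network has $O(n\log n)$ vertices. Compute a minimum separator $S$ by Theorem~\ref{thm:cuts}, part 1. Let $X$ be the set of vertices of $V$ that remain reachable from $s^*$ after deleting $S$.

The separator contains the supply vertices of $V\setminus X$, the demand vertices of $X$, and both ports of every edge in $\delta^+X$. By \eqref{eq:dom}, its capacity is at least
\[
b^+(V)-b(X)+u(\delta^+X).
\]
Now fix a set $Y$ attaining $\Delta(b,\kappa u)$, where $\kappa=4\beta(q+2)$. The supply vertices of $V\setminus Y$, the demand vertices of $Y$ and the ports of the edges in $\delta^+Y$ form a separator. Its capacity is at most $b^+(V)-b(Y)+2\beta\,\hat u(\delta^+Y)$. By \eqref{eq:mean} and Markov's inequality, with probability at least $1/2$ this is at most
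\[
b^+(V)-b(Y)+\kappa\,u(\delta^+Y).
\]
Comparing the two bounds shows that $X$ satisfies the lemma with probability at least $1/3$. Run $O(\log n)$ independent trials and return the set with the largest $b(X)-u(\delta^+X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cuts}, part 2]
Use Lemma~\ref{lem:oracle} with $b_s=W$, $b_t=-W$ and $b=0$ elsewhere, where $W=\kappa u(E)+1$. If $F^*$ is the minimum cut value, then $\Delta(b,\kappa u)=W-\kappa F^*>0$. So the returned set contains $s$, omits $t$, and has $u(\delta^+X)\le\kappa F^*$.
\end{proof}

\section{Flows on DAGs}\label{sec:dag}

\begin{lemma}\label{lem:dag}
Consider a DAG with $n$ vertices, a topological order and polynomially bounded integer capacities, and let $1\le K\le n$. We can compute w.h.p.\ an $O(\log^6n)$-approximate pair, with an integral flow, using
\begin{enumerate}
\item $K^2n^{\omega+o(1)}$ work and $K^2\polylog(n)$ depth, and
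\item one round of $K$ simultaneous exact max flow computations, each on at most $4n/K$ vertices and with integer capacities $\poly(n)$.
\end{enumerate}
\end{lemma}

We first show how to clean up a flow that violates conservation slightly. Write $d$ for the vector with $d_s=F$, $d_t=-F$ and zeros elsewhere.

\begin{lemma}\label{lem:extract}
Let $F,C\ge1$ be polynomially bounded integers. In a DAG as above, let $x$ be an integral vector with $0\le x\le Cu$ and $\|\partial x-d\|_1\le F/4$. We can find an integral $s$-$t$ flow that is feasible for $u$ and has value at least $F/(3C)$, in $n^{\omega+o(1)}$ work and $\polylog(n)$ depth.
\end{lemma}
\begin{proof}
Let $r=\partial x-d$. As $r(V)=0$, we have $r^-(V)\le F/8$. Define the throughput
\[
T_v=\mathrm{in}_x(v)+d_v^++r_v^+=\mathrm{out}_x(v)+d_v^-+r_v^- .
\]
Start \emph{good} random walks of total weight $F$ at $s$, and other walks of total weight $r_v^+$ at each $v$. At a vertex $v$, a walk moves to $w$ with probability $P_{vw}=x_{vw}/T_v$. It \emph{succeeds} with probability $d_v^-/T_v$, and it \emph{fails} with probability $r_v^-/T_v$. By induction along the topological order, the walks put weight $T_v$ on each vertex $v$ and weight $x_e$ on each edge $e$. The failing walks have weight $r^-(V)$. So the good walks that succeed form an $s$-$t$ flow $y\le x$ of value at least $7F/8$. Explicitly,
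\[
y_{vw}=F\,Q_{sv}P_{vw}Q_{wt}\,\frac{F}{T_t},\qquad
Q=\sum_{k\ge0}P^k=\prod_{j\le\log n}\bigl(I+P^{2^j}\bigr).
\]

Evaluate $Q$ in fixed-point arithmetic, with exact integer matrix products followed by rounding down. The powers of $P$ are substochastic, so each product amplifies the error in the maximum row sum norm by at most a constant factor. Thus $O(\log n)$ bits give any inverse polynomial accuracy $\varepsilon$. We obtain dyadic nonnegative underestimates, within $\varepsilon$, of the feasible flow $y/C$ and of its value $\varphi\ge7F/(8C)$.

Add an edge $(t,s)$ of cost $-1$ that carries the estimated value. Add a dummy vertex that absorbs all remaining imbalances through edges of cost $u(E)+1$. Original edges have cost $0$. For small enough $\varepsilon=1/\poly(n)$, this circulation has cost at most $-\varphi/2$. Round it by Lemma~\ref{lem:round}. The edge $(t,s)$ then carries at most $u(E)$, so any flow on a dummy edge would make the cost positive. What remains is a feasible integral $s$-$t$ flow of value at least $\varphi/2\ge F/(3C)$.
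\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dag}]
Let $\kappa=O(\log^3n)$ be large enough for all calls to Lemma~\ref{lem:oracle} below. Compute a $\kappa$-approximate minimum cut $X_0$ and let $F_0=\lceil u(\delta^+X_0)/\kappa\rceil$. Then a flow of value $F_0$ exists. If $F_0=0$, return $X_0$ and the zero flow. Otherwise put $\bar u=32n^2u$ and $F=32n^2F_0$.

Split the topological order into $K$ intervals of at most $\lceil n/K\rceil$ vertices, called \emph{blocks}. Let $E_\times$ be the set of edges between different blocks, and let $\bar u_0$ be $\bar u$ restricted to the other edges. Fix a flow of value $F$ that is feasible for $\bar u$, and let $f^*$ be its restriction to $E_\times$. Every path has fewer than $K$ edges in $E_\times$, so $\|f^*\|_1\le KF$. Add a dummy coordinate to $f^*$ so that its entries sum to exactly $KF$.

\paragraph{Finding the flow between blocks.}
We use the multiplicative weights method \cite{AHK12}. Maintain a probability vector $\pi$ on $E_\times$ and the dummy coordinate, initially uniform. In each iteration, let $f\ge0$ be an integer vector on $E_\times$ with $|f_e-KF\pi_e|\le1$. Put $b=d-\partial f$ and run two tests.
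\begin{enumerate}
\item[(a)] If $\sum_{e\in E_\times}(f_e-\bar u_e)^+>F/16$, let $h$ be the indicator vector of the edges with $f_e>\bar u_e$.
\item[(b)] Otherwise, apply Lemma~\ref{lem:oracle} to $b$ and $\bar u_0$ to get a set $X$. If $b(X)-\bar u_0(\delta^+X)>F/16$, let $h_e$ be $1$ on the edges of $E_\times$ entering $X$, $-1$ on those leaving $X$, and $0$ elsewhere.
\end{enumerate}
If neither test fires, stop. Otherwise multiply each $\pi_e$ by $\exp(-h_e/(64K))$ and renormalize, with $h=0$ on the dummy coordinate. It suffices to store the integer sums of the vectors $h$, from which $f$ is computed with $O(\log n)$-bit arithmetic.

Whenever a test fires, $\langle h,f-f^*\rangle>F/16$. In case (a) this holds because $f^*\le\bar u$. In case (b), the supplies $b^*=d-\partial f^*$ can be routed inside the blocks. Hence $b^*(X)\le\bar u_0(\delta^+X)$, and $\langle h,f-f^*\rangle=b(X)-b^*(X)>F/16$. Rounding contributes at most $n^2\le F/32$. So with $\pi^*=f^*/(KF)$,
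\[
\langle h,\pi-\pi^*\rangle\ge\frac1{32K}.
\]
Let $\xi=1/(64K)$. Since $\ln\sum_e\pi_e\exp(-\xi h_e)\le-\xi\langle h,\pi\rangle+\xi^2$, each update decreases the relative entropy $\sum_e\pi^*_e\ln(\pi^*_e/\pi_e)$ by at least $\xi/(32K)-\xi^2=\xi^2$. This quantity is nonnegative and starts at $O(\log n)$. The loop therefore stops after $O(K^2\log n)$ iterations.

\paragraph{Solving the blocks.}
When the loop stops, Lemma~\ref{lem:oracle} gives $\Delta(b,\kappa\bar u_0)\le F/16$. Let $f'=\min(f,\bar u)$ and $b'=d-\partial f'$. Test (a) did not fire, so $|b'(Y)-b(Y)|\le F/16$ for every set $Y$. Hence $\Delta(b',\kappa\bar u_0)\le F/8$.

By \eqref{eq:gale}, one max flow computation gives $0\le g\le\kappa\bar u_0$ with $\|b'-\partial g\|_1\le F/4$. There are no edges between blocks in this instance. So it splits into $K$ independent instances, each with at most $\lceil n/K\rceil+2\le4n/K$ vertices.

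The vector $x=f'+g$ satisfies Lemma~\ref{lem:extract} with $C=32n^2\kappa$. We obtain a feasible flow of value at least $F_0/(3\kappa)$. Together with $X_0$, whose capacity is at most $\kappa F_0$, it forms a $3\kappa^2$-approximate pair.
\end{proof}

\section{Full Algorithm}\label{sec:full}

\subsection{Max Flow}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use bit scaling \cite{Gab85}. After doubling a maximum flow and appending the next bit of each capacity, at most $m$ further units can be sent. So the residual capacities may be capped at $m$. An instance on $k$ vertices thus reduces to $O(\log U)$ consecutive instances with capacities at most $k^2$. It remains to solve these in $n^{\omega+o(1)}$ work and $n^{o(1)}$ depth. A minimum cut is then found by reachability in the residual graph.

\paragraph{The recursion.}
Let $n$ be the size of the original input, and let $K$ be fixed below. To solve an instance exactly, apply bit scaling and then Theorem~\ref{thm:hjs}. Answer an oracle call on $k'\le K$ vertices by a sequential $O(k'^3)$-time max flow algorithm. Answer any other oracle call by Lemma~\ref{lem:dag}, and solve its $K$ exact instances recursively.

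A maximum flow can be verified with one transitive closure. We run $O(\log n)$ independent copies of each recursive call, stop any copy that exceeds its resource bounds, and keep a verified answer. Likewise we use $O(\log n)$ trials in Lemma~\ref{lem:oracle}, also on small graphs. Then all calls succeed w.h.p.

\paragraph{Complexity.}
Every recursive instance has capacities $\poly(n)$, because bit scaling is applied anew at each level. Choose $\eta=n^{o(1)}$ with $\eta\ge\log n$, so that the following holds for each instance with $k\le n$ vertices, counting scaling and repetitions.
\begin{itemize}
\item Its oracle calls occur in at most $\eta$ rounds and have at most $\eta k$ vertices in total.
\item Outside the recursive calls, it takes at most $\eta K^3k^{\omega}$ work and $\eta K^3$ depth.
\end{itemize}
By Theorem~\ref{thm:hjs} and Lemma~\ref{lem:dag}, such an $\eta$ exists and does not depend on $K$.

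The children of an instance with $k$ vertices have at most $4\eta k/K$ vertices each, and at most $4\eta k$ in total. Take
\[
K=\bigl\lceil 4\eta\cdot2^{\sqrt{\log n\,\log\eta}}\bigr\rceil=n^{o(1)}.
\]
The recursion then has $D\le\sqrt{\log n/\log\eta}+2$ levels, so $(4\eta)^D=n^{o(1)}$. The instances at level $j$ have at most $n$ vertices each and $(4\eta)^jn$ in total. The total work is therefore at most
\[
\sum_{j<D}\eta K^3\,n^{\omega-1}\,(4\eta)^jn=n^{\omega+o(1)}.
\]
The depth at level $j$ is at most $\eta K^3$ plus $\eta$ times the depth at level $j+1$. The total depth is at most $D\eta^{D}K^3=n^{o(1)}$.
\end{proof}

\subsection{Min-Cost Flow}

We combine proximity scaling \cite{HS90} with the layered cut construction of Ishikawa \cite{Ish03}.

\begin{proof}[Proof of Corollary~\ref{cor:cost}]
Adding an edge $(t,s)$ of large capacity and very negative cost turns the problem into a minimum cost circulation with costs $c$. Its dual is to minimize
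\[
\Phi_c(y)=\sum_{e=(v,w)}u_e\,(y_w-y_v-c_e)^+,
\]
and an integral minimizer exists. Given one, saturate the edges with $y_w-y_v>c_e$ and delete those with $y_w-y_v<c_e$. Then restore conservation with one max flow on the other edges. By complementary slackness this is possible and gives an optimal circulation.

We reveal the costs bit by bit, starting from zero costs and $y=0$. Doubling the costs doubles a minimizer. So in each of $O(\log n)$ phases we know an integral minimizer $\bar y$ of some $\Phi_{\bar c}$, and seek one of $\Phi_c$, where $\|c-\bar c\|_\infty\le1$.

\paragraph{Proximity.}
Among the integral minimizers $y$ of $\Phi_c$ with $z=y-\bar y\ge0$, choose one with the least $z(V)$. We claim $z\le n-1$. Otherwise some integer $k\ge0$ is not a value of $z$, while $X=\{v:z_v>k\}$ is nonempty. For $e=(v,w)$, let $p_e=y_w-y_v-c_e$ and $\bar p_e=\bar y_w-\bar y_v-\bar c_e$. If $e$ enters $X$, then $z_w-z_v\ge2$, and so $p_e\ge\bar p_e+1$. If $e$ leaves $X$, then similarly $p_e\le\bar p_e-1$. By convexity of each term,
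\[
\Phi_c(y-\mathbf 1_X)+\Phi_{\bar c}(\bar y+\mathbf 1_X)\le\Phi_c(y)+\Phi_{\bar c}(\bar y).
\]
So $y-\mathbf 1_X$ is also a minimizer, contradicting the choice of $y$.

\paragraph{One phase is one cut.}
We minimize over $z\in\{0,\dots,n-1\}^V$. Create vertices $(v,i)$ for $1\le i<n$, where lying on the source side means $z_v\ge i$. Identify $(v,i)$ with the source for $i\le0$ and with the sink for $i\ge n$. Edges $(v,i+1)\to(v,i)$ of large capacity enforce consistency.

For $e=(v,w)$, let $r_e=c_e-\bar y_w+\bar y_v$, and add an edge $(w,i+r_e)\to(v,i)$ of capacity $u_e$ for every integer $i$. Exactly $(z_w-z_v-r_e)^+$ of these edges are cut. All but $O(n)$ of them join two terminals. Those contribute a constant and are omitted.

The resulting network has $O(n^2)$ vertices and polynomially bounded capacities. By Theorem~\ref{thm:main}, each phase takes $n^{2\omega+o(1)}$ work and $n^{o(1)}$ depth.
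\end{proof}

\begin{thebibliography}{ABPS26}\small
\bibitem[ABPS26]{ABPS26} V. Ashvinkumar, A. Bernstein, M. Probst Gutenberg, T. Saranurak. Parallel reachability and shortest paths on non-sparse digraphs: near-linear work and sub-square-root depth. arXiv:2605.03892, 2026.
\bibitem[AHK12]{AHK12} S. Arora, E. Hazan, S. Kale. The multiplicative weights update method: a meta-algorithm and applications. \emph{Theory of Computing}, 2012.
\bibitem[AKL+24]{AKL24} A. Agarwal, S. Khanna, H. Li, P. Patil, C. Wang, N. White, P. Zhong. Parallel approximate maximum flows in near-linear work and polylogarithmic depth. \emph{SODA}, 2024.
\bibitem[BGJV25]{BGJV25} J. van den Brand, H. Gholizadeh, Y. Jiang, T. de Vos. Parallel minimum cost flow in near-linear work and square root depth for dense instances. arXiv, March 2025.
\bibitem[BK96]{BK96} A. Bencz\'ur, D. Karger. Approximating $s$-$t$ minimum cuts in $\tO(n^2)$ time. \emph{STOC}, 1996.
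\bibitem[Che97]{Che97} J. Cheriyan. Randomized $\tO(M(|V|))$ algorithms for problems in matching theory. \emph{SIAM J. Comput.}, 1997.
\bibitem[CKL+22]{CKL22} L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. \emph{FOCS}, 2022.
\bibitem[Coh95]{Coh95} E. Cohen. Approximate max-flow on small depth networks. \emph{SIAM J. Comput.}, 1995.
\bibitem[Coh97]{Coh97} E. Cohen. Size-estimation framework with applications to transitive closure and reachability. \emph{J. Comput. Syst. Sci.}, 1997.
\bibitem[Edm67]{Edm67} J. Edmonds. Systems of distinct representatives and linear algebra. \emph{J. Res. Nat. Bur. Standards}, 1967.
\bibitem[Gab76]{Gab76} H. Gabow. Using Euler partitions to edge color bipartite multigraphs. \emph{Int. J. Comput. Inf. Sci.}, 1976.
\bibitem[Gab85]{Gab85} H. Gabow. Scaling algorithms for network problems. \emph{J. Comput. Syst. Sci.}, 1985.
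\bibitem[GS13]{GS13} H. Gabow, P. Sankowski. Algebraic algorithms for $b$-matching, shortest undirected paths, and $f$-factors. \emph{FOCS}, 2013.
\bibitem[GSS82]{GSS82} L. Goldschlager, R. Shaw, J. Staples. The maximum flow problem is log space complete for P. \emph{Theor. Comput. Sci.}, 1982.
\bibitem[HJS26]{HJS26} B. Haeupler, Y. Jiang, T. Saranurak. DAG projections: reducing distance and flow problems to DAGs. arXiv:2604.04752, 2026.
\bibitem[HS90]{HS90} D. Hochbaum, J. G. Shanthikumar. Convex separable optimization is not much harder than linear optimization. \emph{J. ACM}, 1990.
\bibitem[Ish03]{Ish03} H. Ishikawa. Exact optimization for Markov random fields with convex priors. \emph{IEEE Trans. Pattern Anal. Mach. Intell.}, 2003.
\bibitem[KaP26]{KaP26} A. Karczmarz, P. Pilarski. Strongly polynomial parallel maximum flow revisited. \emph{ESA}, 2026. arXiv:2608.12171.
\bibitem[KoP26]{KoP26} S. Kogan, M. Parter. $\tO(1)$-depth parallel reachability faster than transitive closure. arXiv:2608.13231, 2026.
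\bibitem[KP91]{KP91} E. Kaltofen, V. Pan. Processor efficient parallel solution of linear systems over an abstract field. \emph{SPAA}, 1991.
\bibitem[KUW86]{KUW86} R. Karp, E. Upfal, A. Wigderson. Constructing a perfect matching is in Random NC. \emph{Combinatorica}, 1986.
\bibitem[Lov79]{Lov79} L. Lov\'asz. On determinants, matchings, and random algorithms. \emph{FCT}, 1979.
\bibitem[LS14]{LS14} Y. T. Lee, A. Sidford. Path finding methods for linear programming. \emph{FOCS}, 2014.
\bibitem[MVV87]{MVV87} K. Mulmuley, U. Vazirani, V. Vazirani. Matching is as easy as matrix inversion. \emph{Combinatorica}, 1987.
\bibitem[Ope26]{Ope26} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, October 2026.
\bibitem[OS93]{OS93} J. Orlin, C. Stein. Parallel algorithms for the assignment and minimum-cost flow problems. \emph{Oper. Res. Lett.}, 1993.
\end{thebibliography}

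\end{document}
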